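\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Generic inverse spectral problem]{Eigenvalue clusters and the generic inverse spectral problem on the sphere and the hemisphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generic smooth potential $V$ on the round two-dimensional sphere is determined by the spectrum of $-\Delta+V$, up to an isometry and among all smooth real potentials. We prove the same for a generic smooth Robin coefficient on the equator of the hemisphere. Genericity is meant in the sense of Baire category; no symmetry, analyticity or smallness is assumed. The only spectral data used are the heat invariants and the limiting density of the eigenvalue clusters.
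\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Two eigenvalue problems with clusters}
Let $S^d$ be the unit sphere in $\R^{d+1}$ and let $C^\infty(S^d)$ be the Fr\'echet space of smooth \emph{real-valued} functions on it. We split a function into its even and odd parts,
\[
u_\ev(x)=\tfrac12(u(x)+u(-x)),\qquad u_\od(x)=\tfrac12(u(x)-u(-x)).
\]

Our first problem is the Schr\"odinger equation
\[
-\Delta u+Vu=\lambda u\quad\text{on $S^2$},\qquad V\in C^\infty(S^2).
\]
Its eigenvalues $\lambda_1(V)\le\lambda_2(V)\le\cdots$, repeated according to multiplicity, form clusters around the points $\ell(\ell+1)$. Let $TV(x)$ be the mean of $V$ over the great circle orthogonal to $x$. Weinstein \cite{We} proved that, for $F\in C_0^\infty(\R)$,
\begin{equation}\label{a1}
\lim_{\ell\to\infty}\frac1{2\ell+1}\sum_{k=1}^{2\ell+1}F\bigl(\lambda_{\ell^2+k}(V)-\ell(\ell+1)\bigr)=\frac1{4\pi}\int_{S^2}F(TV(x))\,dx .
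\end{equation}

Our second problem is the Robin problem on the upper unit hemisphere $\Omega\subset S^2$,
\[
-\Delta u=\lambda u\quad\text{on $\Omega$},\qquad \frac{\partial u}{\partial n}+\sigma u=0\quad\text{on $\partial\Omega=S^1$},\qquad\sigma\in C^\infty(S^1),
\]
with eigenvalues $\lambda_1(\sigma)\le\lambda_2(\sigma)\le\cdots$. These also form clusters. Pushnitski and Wigman \cite[Theorem 1.2]{PW} proved that, for $F\in C_0^\infty(\R)$ with $F(0)=0$,
\begin{equation}\label{a2}
\begin{split}
\lim_{\ell\to\infty}\frac1{\ell+1}\sum_{k=1}^{\ell+1}F\bigl(&\lambda_{\ell(\ell+1)/2+k}(\sigma)-\ell(\ell+1)\bigr)\\
&=\frac1{4\pi}\int_{-\pi}^\pi\int_{-1}^1F\left(\frac{4\sigma_\ev(\varphi)}{\pi\sqrt{1-\xi^2}}\right)d\xi\,d\varphi .
\end{split}
\end{equation}

The right hand sides of \eqref{a1} and \eqref{a2} do not see the odd part of the perturbation, and they do not change if $TV$ or $\sigma_\ev$ is rearranged. We ask whether the spectrum nevertheless determines the perturbation.

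\subsection{Main results}
A set is \emph{residual} if it contains a countable intersection of open dense sets. Residual subsets of $C^\infty(S^d)$ are dense.

\begin{theorem}\label{thm.a1}
There is a residual set $\mathcal R\subset C^\infty(S^2)$ with the following property. If $V\in\mathcal R$, $\wt V\in C^\infty(S^2)$ and $\lambda_k(\wt V)=\lambda_k(V)$ for all $k$, then $\wt V=V\circ A$ for some $A\in O(3)$.
\end{theorem}

\begin{theorem}\label{thm.a2}
There is a residual set $\mathcal R\subset C^\infty(S^1)$ with the following property. If $\sigma\in\mathcal R$, $\wt\sigma\in C^\infty(S^1)$ and $\lambda_k(\wt\sigma)=\lambda_k(\sigma)$ for all $k$, then $\wt\sigma(\varphi)=\sigma(\pm\varphi+\varphi_0)$ for some $\varphi_0$ and some choice of sign.
\end{theorem}

\subsection{Discussion}
Both theorems are global: $\wt V$ and $\wt\sigma$ are not assumed to be generic, or to be close to $V$ and $\sigma$. In particular, every isospectral deformation of a generic $V$ or $\sigma$ is trivial. By a theorem of Smith \cite{Sm}, a bounded real potential isospectral to a smooth one is itself smooth, so Theorem~\ref{thm.a1} extends to $\wt V\in L^\infty(S^2)$.

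We prove more than is stated. A generic $V$ is determined by the coefficients of the small time expansion of the heat trace (the \emph{heat invariants}) together with the limit \eqref{a1}. The same holds for $\sigma$ and \eqref{a2}. No correction terms to these limits are needed, even for the odd part. For comparison, the analogue of Theorem~\ref{thm.a1} on the circle is false: the isospectral set of a generic Hill operator is an infinite-dimensional torus \cite{MT}.

The sets $\mathcal R$ come from a category argument, and we have no test for deciding whether a given function belongs to them. We do not know whether \emph{every} smooth $V$ or $\sigma$ is spectrally determined. Spheres of higher dimension are not treated here.

\subsection{Related results}
Formula \eqref{a1} was developed further by Guillemin \cite{G1}, Widom \cite{Wi} and Colin de Verdi\`ere \cite{CdV1}. Its correction terms, the band invariants, were studied in \cite{G2,Ur}. The inverse problem for potentials on $S^2$ goes back to Guillemin \cite{G1,G3}. The uniqueness and rigidity results on the sphere that we know of concern special potentials, such as the zonal ones considered by Gurarie \cite{Gu}. To our knowledge, it was not known whether the spectrally determined potentials are dense.

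On flat tori \cite{ERT} and negatively curved surfaces \cite{GK}, inverse results are obtained by separating closed geodesics according to their lengths. This is impossible on the sphere and the hemisphere, where all geodesics have a common period.

The Robin spectrum of the hemisphere with constant $\sigma$ was analysed by Rudnick and Wigman \cite{RW}. The recovery of a variable Robin coefficient from the spectrum was initiated by Guillemin and Melrose \cite{GM} for ellipses; see also Hezari \cite{He} and Vig \cite{Vi}. These results assume reflection symmetries.

Several ideas in our proof are borrowed. Bounding Sobolev norms by heat invariants is the method behind the compactness theorems of Br\"uning \cite{Br} and Melrose \cite{Me}. Lemma~\ref{lma.b3} is a form of Fort's theorem \cite{Fo} on semicontinuous set-valued maps. The splitting of frequencies in Section~\ref{sec.c} is a simple case of Bony's paralinearisation \cite{Bo}. The recovery of a function of one variable from its slopes on level sets appears in Colin de Verdi\`ere's semiclassical inverse problem \cite{CdV2}.

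\section{Definitions and key steps of the proof}

\subsection{Summary}
Suppose that $\wt V$ is isospectral to $V$. For generic $V$ this situation persists: every potential near $V$ is isospectral to a potential near $\wt V$. We add to $V$ a very small, rapidly oscillating function, and study the accompanying perturbation of $\wt V$. The heat invariants bound its size at each frequency, while the cluster density forces it to produce a prescribed oscillatory integral. Comparing the two requirements gives a new invariant, the joint distribution of $TV$ and $\abs{\nabla TV}^2$. We then repeat the argument with the new invariant and recover the even part of $V$. In a third round the perturbation of the even part is known exactly, and the odd part can be read from the heat invariants.

\subsection{Notation and preliminaries}
We treat the two problems together, working on $S^d$ with $d\in\{1,2\}$. When $d=1$, we write $V$ in place of $\sigma$ and set $TV=V_\ev$. Throughout,
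\[
f=TV,\qquad \wt f=T\wt V .
\]
Integrals are over $S^d$ unless stated otherwise. The \emph{distribution} of a map defined on $S^d$ is the image of the surface measure under this map. A value that is not attained counts as a regular value.

Let $D=(1-\Delta)^{1/2}$ on $S^d$. We write $\norm{u}$ for the $L^2$ norm and $\norm{u}_m=\norm{D^mu}$. Let $\Pi_L$ be the projection onto spherical harmonics of degree $L$, and let $\Lambda_L$ be the corresponding eigenvalue of $D$. Then $T\Pi_L=t_L\Pi_L$, where $t_L=0$ for odd $L$. For even $L$ we have $t_L=1$ if $d=1$, and $t_L=P_L(0)$ if $d=2$, with $P_L$ the Legendre polynomial. Hence
\begin{equation}\label{b1}
t_L\ne0,\qquad t_L^2\Lambda_L^{d-1}\to c>0\qquad(L\text{ even},\ L\to\infty).
\end{equation}
So $T$ annihilates odd functions and is an automorphism of the space of smooth even functions. It commutes with $O(d+1)$ and is bounded on every $C^k$.

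We use the following consequence of the H\"older and Gagliardo--Nirenberg inequalities \cite[Section 13.3]{Ta}. Let $0\le k<n$ and $m_1,\dots,m_p\le n$. Then, uniformly for $u$ in a bounded subset of $C^k$,
\begin{equation}\label{b2}
\int\prod_{i=1}^p\abs{\nabla^{m_i}u}\le C(1+\norm u_n)^{\vartheta},\qquad\text{provided}\quad\vartheta:=\frac{\sum_i(m_i-k)_+}{n-k}\le2 .
\end{equation}

\subsection{The spectral data}
The heat invariants are continuous functionals of $V\in C^\infty(S^d)$. By a \emph{monomial} of orders $m_1\ge\dots\ge m_p\ge0$ we mean the integral of a complete metric contraction of $\nabla^{m_1}V\otimes\dots\otimes\nabla^{m_p}V$.

\begin{proposition}\label{prp.b1}
For every $n\ge4$, a constant multiple $A_n$ of one of the heat invariants has the following properties.
\begin{enumerate}[\rm(i)]
\item Uniformly on bounded subsets of $C^0$,
\[
A_n(V)=\norm V_n^2+O(1+\norm V_n^{2-1/n}).
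\]
\item If $d=2$, then with $r_n=4n+2$,
\[
A_n(V)=\norm V_n^2+r_n\int V\abs{\nabla^{n-1}V}^2+\frac{r_nr_{n-1}}2\int V^2\abs{\nabla^{n-2}V}^2+E_n(V).
\]
Here $E_n(V)$ is the sum of an affine function of $\int V$, a form $\jap{Q_n(\Delta)V,V}$ with $Q_n$ a polynomial of degree at most $n-1$, and a linear combination of monomials with $p\ge3$, $m_1\le n$ and $\sum m_i\le2n-2$. These monomials satisfy $m_1+m_2\le2n-3$ if $p=3$, and $m_1+m_2\le 2n-5$ if $p\ge4$.
\end{enumerate}
If $d=1$, the heat invariants also determine $\int V^2$ and functionals $A'_n$, $n\ge4$, such that uniformly on bounded subsets of $C^1$
\begin{equation}\label{b3}
A_n'(V)=\int V\,(V^{(n)})^2+O(1+\norm V_n^{2-1/n}).
\end{equation}
\end{proposition}

This is a computation of a standard kind, given in Appendix~\ref{app.A}. By (i), if $V$ and $\wt V$ have the same heat invariants and range over a bounded subset of $C^0$, then for $n\ge4$
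\begin{equation}\label{b4}
\norm{\wt V}_n\le C_n(1+\norm V_n),\qquad\text{and}\qquad \norm{\wt V}_n/\norm V_n\to1\ \text{ as }\ \norm V_n\to\infty .
\end{equation}

\begin{lemma}\label{lma.b2}
The cluster density \eqref{a1} or \eqref{a2} determines the distribution of $f$.
\end{lemma}
\begin{proof}
For $d=2$ this is immediate. For $d=1$, regard $\varphi$ and $\xi$ as independent uniform random variables, and put $X=\sigma_\ev(\varphi)$, $Y=4/(\pi\sqrt{1-\xi^2})$. Then \eqref{a2} determines the law of $XY$. For real $s$,
\[
\mathbb E\bigl[\abs{XY}^{is};\pm XY>0\bigr]=\mathbb E\bigl[\abs X^{is};\pm X>0\bigr]\cdot\Bigl(\frac4\pi\Bigr)^{is}\frac{\sqrt\pi\,\Gamma(1-is/2)}{2\,\Gamma(3/2-is/2)} .
\]
The last factor never vanishes, so the law of $X$ is determined.
\end{proof}

\subsection{Three equivalence relations}
For $j=0,1,2$ we write $V\sim_j\wt V$ if $V$ and $\wt V$ have the same heat invariants and, in addition,
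\begin{itemize}
\item[] $j=0$: \ $f$ and $\wt f$ have the same distribution;
\item[] $j=1$: \ $(f,\abs{\nabla f}^2)$ and $(\wt f,\abs{\nabla\wt f}^2)$ have the same distribution;
\item[] $j=2$: \ $f=\wt f$, that is, $V_\ev=\wt V_\ev$.
\end{itemize}
Each relation is closed in $C^\infty(S^d)\times C^\infty(S^d)$.

We call $V$ \emph{stable} for $\sim_j$ if, for every $\wt V\sim_jV$ and every $\eps>0$, there is a neighbourhood $\mathcal U$ of $V$ in $C^\infty(S^d)$ such that
\[
\text{for each $V'\in\mathcal U$ there is $\wt V'\sim_jV'$ with }\norm{\wt V'-\wt V}_{C^5}\le\eps .
\]
Note that $\mathcal U$ contains all smooth functions sufficiently close to $V$ in some fixed $C^k$ norm.

\begin{lemma}\label{lma.b3}
For each $j$, the stable functions form a residual set.
\end{lemma}
\begin{proof}
Consider the countable family of closed $C^5$-balls $B\subset C^\infty(S^d)$ with rational radii and centres in a countable dense set. Let $B^*$ be the set of functions equivalent to a member of $B$. This set is closed. Indeed, if $V_i\to V$ and $V_i\sim_j\wt V_i\in B$, then by \eqref{b4} the sequence $\wt V_i$ is bounded in every Sobolev space. A subsequence converges in $C^\infty$, and its limit lies in $B$ and is equivalent to $V$.

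So the boundary of each $B^*$ is closed and nowhere dense. Suppose that $V$ lies in none of these boundaries. Given $\wt V\sim_j V$ and $\eps$, choose $B\ni\wt V$ of diameter at most $\eps$. Then $V\in B^*$, and we may take $\mathcal U$ to be the interior of $B^*$.
\end{proof}

\subsection{Typical functions}
Fix a point $o\in S^d$. For an even function $g$ and $A\in O(d+1)/\{\pm I\}$, let $J^k_g(A)$ be the $k$-jet of $g\circ A$ at $o$. We call $V$ \emph{typical} if:
\begin{enumerate}[(T1)]
\item $f$ is a Morse function and, if $d=2$, the Jacobian of $(f,\abs{\nabla f}^2)$ is non-zero almost everywhere;
\item $J^k_f$ is an embedding for some $k$;
\item zero is a regular value of $V_\od$;
\item $V$ is stable for $\sim_0$, $\sim_1$ and $\sim_2$.
\end{enumerate}
Conditions (T1)--(T3) hold on a residual set by transversality; see Appendix~\ref{app.B}. By Lemma~\ref{lma.b3}, the typical functions form a residual set.

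The three key steps are as follows. In each of them $V$ is typical and $\wt V$ is an arbitrary element of $C^\infty(S^d)$.

\begin{theorem}\label{thm.b4}
If $V\sim_0\wt V$, then $V\sim_1\wt V$.
\end{theorem}

\begin{theorem}\label{thm.b5}
If $V\sim_1\wt V$, then $V\sim_2\wt V\circ A$ for some $A\in O(d+1)$.
\end{theorem}

\begin{theorem}\label{thm.b6}
If $V\sim_2\wt V$, then $\wt V_\od=V_\od$ or $\wt V_\od=-V_\od$.
\end{theorem}

\subsection{Proof of Theorems~\ref{thm.a1} and \ref{thm.a2}}
Let $\mathcal R$ be the set of typical functions. Let $V\in\mathcal R$ and let $\wt V$ be isospectral to $V$. By Lemma~\ref{lma.b2}, $V\sim_0\wt V$. By Theorems~\ref{thm.b4} and \ref{thm.b5}, $V\sim_2\wt V\circ A$ for some $A$. By Theorem~\ref{thm.b6}, $\wt V\circ A=V_\ev\pm V_\od$. Thus $\wt V(Ax)=V(\pm x)$ for all $x$.
\qed

\subsection{The structure of the rest of the paper}
Section~\ref{sec.c} contains the inequality obtained from high frequency perturbations. We use it in Section~\ref{sec.d} to prove Theorems~\ref{thm.b4} and \ref{thm.b5}. Theorem~\ref{thm.b6} is proved in Section~\ref{sec.e}.

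\section{High frequency perturbations}\label{sec.c}

\subsection{Overview}
To a smooth function $g$ we associate a map $\Phi(g)$, a phase $\Theta(g)$ and an amplitude $b(g)$, in one of two ways:
\begin{align*}
j=0:\quad&\Phi(g)=g,&&\Theta(g)=g,&&b(g)=\chi(\Phi(g));\\
j=1:\quad&\Phi(g)=(g,\abs{\nabla g}^2),&&\Theta(g)=\alpha g+\beta\abs{\nabla g}^2,&&b(g)=\chi(\Phi(g))\,\nabla g\cdot\nabla\Theta(g).
\end{align*}
Here $\chi\in C_0^\infty(\R^{j+1})$ is real, and $\alpha,\beta$ are real constants with $\beta\neq0$. The case $j=1$ is used only for $d=2$. The aim of this section is the following statement.

\begin{proposition}\label{prp.c1}
Let $j\in\{0,1\}$, let $V$ be stable for $\sim_j$, and let $\wt V\sim_jV$. Suppose that $\supp\chi$ consists of regular values of both $\Phi(f)$ and $\Phi(\wt f)$. Let $a$ be a smooth even real function such that $\nabla\Theta(f)\ne0$ on $\supp a$, and let $\Sigma$ be the set of values of $\abs{\nabla\Theta(f)}$ on $\supp a$. Then
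\begin{equation}\label{c1}
\Bigl(\int a\,b(f)\Bigr)^2\le\int a^2\cdot\int_{\{\abs{\nabla\Theta(\wt f)}\in\Sigma\}}b(\wt f)^2 .
\end{equation}
\end{proposition}

We may assume that $a\not\equiv0$. Put $\theta=\Theta(f)$. Fix a small $\eps>0$ and a large integer $K\ge10$. For $N\to\infty$, define
\[
w_N=a\cos(N\theta),\qquad V_N=V+N^{-K}T^{-1}w_N ,
\]
where $T$ is inverted on even functions. By \eqref{b1} and the Sobolev embedding, $V_N\to V$ in $C^{K-2}$. By stability, if $K$ is large enough, then for all large $N$ there are $\wt V_N\sim_jV_N$ with $\norm{\wt V_N-\wt V}_{C^5}\le\eps$. We write
\[
f_N=TV_N=f+N^{-K}w_N,\qquad\wt f_N=T\wt V_N .
\]
Below, $\eps$ and $K$ stay fixed as $N\to\infty$, and the implied constants may depend on them.

\subsection{The frequencies of $\wt f_N$}

\begin{lemma}\label{lma.c2}
Let $\theta_N$ be real and bounded in $C^3$, and let $a_N$ be bounded in $C^2$. If $\psi$ is continuous on $[0,\infty)$ and tends to zero at infinity, then
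\[
\bigl\|\psi(D/N)(a_Ne^{iN\theta_N})-\psi(\abs{\nabla\theta_N})a_Ne^{iN\theta_N}\bigr\|\to0 .
\]
\end{lemma}
\begin{proof}
For $z\notin\R$, direct differentiation gives
\[
(N^{-2}D^2-z)\frac{a_Ne^{iN\theta_N}}{\abs{\nabla\theta_N}^2-z}=a_Ne^{iN\theta_N}+O(1/N).
\]
This proves the claim for $\psi(\xi)=(\xi^2-z)^{-1}$. Linear combinations of such functions are dense in the uniform norm.
\end{proof}

Let $\nu$ be the image of the measure $\frac12a^2dx$ under $\abs{\nabla\theta}$. It is supported in the compact set $\Sigma\subset(0,\infty)$.

\begin{lemma}\label{lma.c3}
Let $\psi$ be a continuous function on $[0,\infty)$ of polynomial growth, with $\psi(\xi)=O(\xi^{K+2})$ as $\xi\to0$. Then
\[
\limsup_{N\to\infty}N^K\norm{\psi(D/N)\wt f_N}\le\norm\psi_{L^2(\nu)} .
\]
\end{lemma}
\begin{proof}
In this proof, convergence of measures on $[0,\infty)$ means convergence of the integrals of all continuous functions of polynomial growth. Lemma~\ref{lma.c2}, the oscillation of $\cos(2N\theta)$ on $\supp a$ and the bounds $\norm{w_N}_m=O(N^m)$ give
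\[
\sum_L\norm{\Pi_Lw_N}^2\delta_{\Lambda_L/N}\to\nu .
\]
For a smooth function $U$, set
\[
\mu_N[U]=N^{2K-d+1}\sum_L(\Lambda_L/N)^{2K+2}\norm{\Pi_LU}^2\,\delta_{\Lambda_L/N}.
\]
The moment of order $2i$ of this measure is $N^{-2i-d-1}\norm U_{K+1+i}^2$. In particular $\mu_N[V]\to0$, and so by \eqref{b1}
\[
\mu_N[V_N]\to\mu:=c^{-1}\xi^{2K+d+1}\nu .
\]
As $\mu\ne0$, we have $\norm{V_N}_n\to\infty$ for $n>K$. By \eqref{b4}, the even moments of $\mu_N[\wt V_N]$ also converge to those of $\mu$. Since $\mu$ has compact support, it follows that $\mu_N[\wt V_N]\to\mu$.

Finally, with $\xi=\Lambda_L/N$,
\[
N^{2K}\abs{\psi(\xi)}^2\norm{\Pi_L\wt f_N}^2=t_L^2\Lambda_L^{d-1}\cdot\abs{\psi(\xi)}^2\xi^{-2K-d-1}\,\mu_N[\wt V_N](\{\xi\}).
\]
The function $\abs{\psi(\xi)}^2\xi^{-2K-d-1}$ is continuous and vanishes at zero, so any fixed $L$ contributes $o(1)$. Summing over $L$ and using $\limsup_L t_L^2\Lambda_L^{d-1}=c$, we obtain the result.
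\end{proof}

Choose $\eta>0$ with $\Sigma\subset(2\eta,\infty)$, and write $\wt f_N=g_N+h_N$, where $g_N$ is the sum of the components $\Pi_L\wt f_N$ with $\Lambda_L<\eta N$. Lemma~\ref{lma.c3} gives
\begin{gather}
\norm{g_N}_m=o(N^{m-K})\quad(m\ge K+2),\qquad\norm{h_N}_m=O(N^{m-K})\quad(m\ge0),\label{c2}\\
\limsup_{N\to\infty}N^{2K}\norm{h_N}^2\le\frac12\int a^2.\label{c3}
\end{gather}
In particular $h_N\to0$ in $C^5$. Hence, for large $N$, $\norm{g_N-\wt f}_{C^5}\le C\eps$ with $C$ an absolute constant.

\subsection{Linearisation of an oscillatory integral}
Define
\[
I_N(g)=\int e^{iN\Theta(g)}\chi(\Phi(g)).
\]
This quantity depends only on the distribution of $\Phi(g)$. Therefore
\begin{equation}\label{c4}
I_N(f_N)=I_N(\wt f_N).
\end{equation}

\begin{lemma}\label{lma.c4}
Let $g_N,h_N$ be real functions satisfying \eqref{c2}, with $g_N$ in a sufficiently small $C^5$-neighbourhood of $f$ or of $\wt f$. Then
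\[
I_N(g_N+h_N)=c_jN^{j+1}\Bigl(\int b(g_N)e^{iN\Theta(g_N)}h_N+o(N^{-K})\Bigr),
\]
where $c_0=i$ and $c_1=2\beta$.
\end{lemma}
\begin{proof}
We drop the index $N$ from $g_N,h_N$. By the assumption on $\supp\chi$, the gradient $\nabla\Theta(g)$ is bounded away from zero wherever $\Phi(g)\in\supp\chi$. Integrate by parts $K+1$ times in $I_N(g)$, using the vector field $\nabla\Theta(g)/\abs{\nabla\Theta(g)}^2$. Both this field and $\chi(\Phi(g))$ are smooth functions of the $(j+1)$-jet of $g$. The resulting integrand is thus bounded by $CN^{-K-1}$ times a sum of products $\prod_i\abs{\nabla^{m_i}g}$ with $\sum_i(m_i-j-1)_+\le K+1$. By \eqref{b2} with $k=j+1$, and by \eqref{c2},
\[
\abs{I_N(g)}\le CN^{-K-1}(1+\norm g_{K+j+2})=o(N^{j+1-K}).
\]

Next, apply Taylor's formula to the integrand of $I_N(g+h)$, regarded as a function of $(h,\nabla h)$. The quadratic remainder contributes $O(N^2\norm h_1^2)=O(N^{4-2K})$. The linear term in which $\chi$ is differentiated contributes $O(\norm h_j)=O(N^{j-K})$. For $j=0$, the remaining linear term is the one in the statement. For $j=1$, it is
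\[
iN\int e^{iN\Theta(g)}\chi(\Phi(g))\,(\alpha h+2\beta\nabla g\cdot\nabla h)=2\beta N^2\int b(g)e^{iN\Theta(g)}h+O(N\norm h),
\]
by one integration by parts.
\end{proof}

\subsection{Proof of Proposition~\ref{prp.c1}}
We apply Lemma~\ref{lma.c4} to both sides of \eqref{c4}, with the decompositions $f_N=f+N^{-K}w_N$ and $\wt f_N=g_N+h_N$. Since $\int b(f)e^{iN\theta}w_N\to\frac12\int a\,b(f)$, taking real parts gives
\begin{equation}\label{c5}
N^K\jap{u_N,h_N}\to\frac12\int a\,b(f),\qquad u_N:=b(g_N)\cos(N\Theta(g_N)).
\end{equation}
Let $\psi\in C_0^\infty(0,\infty)$ satisfy $0\le\psi\le1$ and $\psi=1$ on $\Sigma$. By Lemma~\ref{lma.c3}, we have $\norm{h_N-\psi(D/N)h_N}=o(N^{-K})$. So $u_N$ may be replaced by $\psi(D/N)u_N$ in \eqref{c5}. By Lemma~\ref{lma.c2}, and one integration by parts in the term containing $\cos(2N\Theta(g_N))$,
\[
\norm{\psi(D/N)u_N}^2=\frac12\int\psi(\abs{\nabla\Theta(g_N)})^2\,b(g_N)^2+o(1).
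\]
The Cauchy--Schwarz inequality and \eqref{c3} now yield
\[
\Bigl(\int a\,b(f)\Bigr)^2\le\int a^2\cdot\sup_{\norm{g-\wt f}_{C^5}\le C\eps}\ \int\psi(\abs{\nabla\Theta(g)})^2\,b(g)^2 .
\]
This inequality no longer involves $K$. We let $\eps\to0$, and then let $\psi$ decrease to the indicator function of $\Sigma$. This gives \eqref{c1}.
\qed

\section{The even part: proof of Theorems~\ref{thm.b4} and \ref{thm.b5}}\label{sec.d}

\subsection{Proof of Theorem~\ref{thm.b4}}
Let $Y\subset\R$ be the set of common regular values of $f$ and $\wt f$. It is open, and it has full measure by Sard's theorem. For a real $\chi\in C_0^\infty(Y)$, define two measures on $(0,\infty)$ by
\[
m(B)=\int_{\{\abs{\nabla f}\in B\}}\chi(f)^2,\qquad\wt m(B)=\int_{\{\abs{\nabla\wt f}\in B\}}\chi(\wt f)^2 .
\]
Their total masses are equal, because $f$ and $\wt f$ have the same distribution.

Let $I\subset(0,\infty)$ be a compact interval. Take a smooth $\psi$ with $0\le\psi\le1$, equal to one on $I$ and supported in a slightly larger compact interval $I'$. Proposition~\ref{prp.c1} with $j=0$ and $a=\chi(f)\psi(\abs{\nabla f})$ gives
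\[
\Bigl(\int\psi\,dm\Bigr)^2\le\wt m(I')\int\psi^2dm\le\wt m(I')\int\psi\,dm .
\]
Hence $m(I)\le\wt m(I')$, and shrinking $I'$ we find $m(I)\le\wt m(I)$. It follows that $m\le\wt m$ as measures. Since the total masses agree, $m=\wt m$.

As $\chi$ is arbitrary, the distributions of $(f,\abs{\nabla f}^2)$ and $(\wt f,\abs{\nabla\wt f}^2)$ coincide on $Y\times\R$. By (T1), the common distribution of $f$ and $\wt f$ is absolutely continuous. So the complement of $Y\times\R$ carries no mass.
\qed

\subsection{Recovering the metric}
For the rest of this section, $V$ is typical and $\wt V\sim_1V$. We put $\Phi=f$ if $d=1$ and $\Phi=(f,\abs{\nabla f}^2)$ if $d=2$, and define $\wt\Phi$ from $\wt f$ in the same way. These maps are even, so we may regard them as maps from the projective space $\R P^d=S^d/\{\pm I\}$ to $\R^d$. They have the same distribution, which is absolutely continuous by (T1).

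\begin{lemma}\label{lma.d1}
Let $z$ be a regular value of both $\Phi$ and $\wt\Phi$, and let $\Phi(x)=z$. Then there is $\wt x$ such that $\wt\Phi(\wt x)=z$ and $d\wt\Phi(\wt x)^{-1}d\Phi(x)$ is a linear isometry.
\end{lemma}
\begin{proof}
If $d=1$, the maps $(f,\abs{f'}^2)$ and $(\wt f,\abs{\wt f'}^2)$ have the same image, namely the support of their common distribution. This is the claim.

Let $d=2$. Since $z$ is a regular value, $\nabla f(x)\ne0$. So the pairs $(\alpha,\beta)$ with $\beta\ne0$ and $\nabla f(x)\cdot\nabla\Theta(f)(x)\ne0$ form a non-empty open set. Fix such a pair. We apply Proposition~\ref{prp.c1} with $j=1$, with $\chi$ supported near $z$ and $\chi(z)=1$, and with $a\ge0$ a bump function supported so close to $\pm x$ that $\int a\,b(f)\ne0$. Then the right hand side of \eqref{c1} is positive. Hence there is a point at which $\wt\Phi\in\supp\chi$ and $\abs{\nabla\Theta(\wt f)}\in\Sigma$. Shrinking the supports of $\chi$ and $a$ and using compactness, we find $\wt x\in\wt\Phi^{-1}(z)$ with
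\[
\abs{\nabla\Theta(\wt f)(\wt x)}^2=\abs{\nabla\Theta(f)(x)}^2 .
\]
Both sides are quadratic forms in $(\alpha,\beta)$. The set $\wt\Phi^{-1}(z)$ is finite, and the zero sets of finitely many non-zero quadratic forms cannot cover an open set. Thus for some $\wt x$ the equality holds for all $(\alpha,\beta)$. This means that $d\wt\Phi(\wt x)\,d\wt\Phi(\wt x)^*=d\Phi(x)\,d\Phi(x)^*$, as required.
\end{proof}

\begin{lemma}\label{lma.d2}
There is a dense set of points $\wt x\in S^d$ such that $\wt f=f\circ A$ in a neighbourhood of $\wt x$, for some $A\in O(d+1)$ depending on $\wt x$.
\end{lemma}
\begin{proof}
The common regular values of $\Phi$ and $\wt\Phi$ form an open dense subset of $\R^d$. Over a small ball in this set, $\Phi$ and $\wt\Phi$ have finitely many smooth inverse branches $s_i$ and $\wt s_k$, with values in $\R P^d$. Let $G_i$ and $\wt G_k$ be the pull-backs of the round metric by these branches. By Lemma~\ref{lma.d1}, for each $i$ the closed sets $\{G_i=\wt G_k\}$ cover the ball, so the union of their interiors is dense in it.

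We obtain an open dense set $Z\subset\R^d$ such that, near each point of $Z$, every $G_i$ coincides with some $\wt G_{k(i)}$. Then $\wt s_{k(i)}\circ s_i^{-1}$ is a local isometry of $\R P^d$, and hence the restriction of an element of $O(d+1)$. It carries $f$ to $\wt f$.

The map $i\mapsto k(i)$ is injective. Otherwise $f$ would have isometric germs at two distinct points of $\R P^d$, contrary to (T2). The distributions of $\Phi$ and $\wt\Phi$ agree, so the sum of the volume densities of the $G_i$ equals the sum of those of the $\wt G_k$. Therefore $i\mapsto k(i)$ is also surjective. Thus every point of $\wt\Phi^{-1}(Z)$ has the required property.

It remains to see that $\wt\Phi^{-1}(Z)$ is dense. If it missed a non-empty open set $O$, then $\wt\Phi(O)$ would have empty interior, and so $d\wt\Phi$ would be singular throughout $O$. By Sard's theorem $\wt\Phi(O)$ would have measure zero. This contradicts the absolute continuity of the distribution of $\wt\Phi$.
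\end{proof}

\subsection{Proof of Theorem~\ref{thm.b5}}
Let $k$ be as in (T2). By Lemma~\ref{lma.d2} and compactness, for every $B\in SO(d+1)$ there is $\Psi(B)\in O(d+1)/\{\pm I\}$ with
\begin{equation}\label{d1}
J^{k+1}_{\wt f}(B)=J^{k+1}_f(\Psi(B)).
\end{equation}
In particular $J^k_{\wt f}=J^k_f\circ\Psi$. Since $J_f^k$ is an embedding, $\Psi$ is unique and smooth.

Let $X$ be a left-invariant vector field on $O(d+1)$. For any even $g$, the derivative $(XJ^k_g)(B)$ is a linear function of $J^{k+1}_g(B)$, and this linear function depends only on $X$. So \eqref{d1} gives $(XJ^k_{\wt f})(B)=(XJ^k_f)(\Psi(B))$. Since $J_f^k$ is an immersion, the chain rule shows that $d\Psi$ maps $X$ to $X$. As $SO(d+1)$ is connected, $\Psi(B)=A_0B$ for a fixed $A_0$.

Comparing the $0$-jets in \eqref{d1}, we find $\wt f=f\circ A_0$. Since $T$ and the heat invariants respect isometries, $V\sim_2\wt V\circ A_0^{-1}$.
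\qed

\section{The odd part: proof of Theorem~\ref{thm.b6}}\label{sec.e}

\subsection{Notation and setup}
Let $V$ be typical and $\wt V\sim_2V$. Write $v=V_\od$ and $\wt v=\wt V_\od$. It suffices to prove
\begin{equation}\label{e1}
\wt v^{\,2}=v^2 .
\end{equation}
Indeed, by (T3) the ratio $\wt v/v$ then extends to a continuous function on $S^d$ with values $\pm1$, which must be constant.

As before, we fix $\eps>0$, take $K\ge10$ large, and choose perturbations $V_N$ which tend to $V$ in $C^{K-2}$. Now $N$ runs through even integers. Let $P_N$ be the even part of $V_N$. By stability for $\sim_2$, for large $N$ there are odd functions $U_N$ such that
\[
\wt V_N=P_N+U_N\ \text{ has the same heat invariants as $V_N$},\qquad\norm{U_N-\wt v}_{C^5}\le C\eps,
\]
with $C$ an absolute constant.

\subsection{The hemisphere}
Let $d=1$. Take a smooth even real function $a\not\equiv0$ and a number $t>0$, and set
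\[
V_N=V+N^{-K}a\,(1+tv)\cos(N\varphi).
\]
Fix $n>K$ divisible by $4$. Let $p_N$, $q_N$ and $\wt q_N$ be $N^{K-n}$ times the $n$-th derivatives of $P_N$, $(V_N)_\od$ and $U_N$ respectively. Then, uniformly in $\varphi$,
\[
p_N=a\cos(N\varphi)+o(1),\qquad q_N=t\,av\cos(N\varphi)+o(1).
\]
Even and odd functions are orthogonal, so \eqref{b4} gives
\[
\norm{\wt q_N}^2=\norm{q_N}^2+o(1)=\tfrac12t^2\norm{av}^2+o(1).
\]
Next, we use $A_n'(V_N)=A_n'(\wt V_N)$ and \eqref{b3}. The integrals of odd functions vanish, and the term $\int P_Np_N^2$ is the same on both sides. We are left with
\[
\int P_Nq_N^2+2\int(V_N)_\od\,p_Nq_N=\int P_N\wt q_N^{\,2}+2\int U_Np_N\wt q_N+o(1).
\]
The second term on the left tends to $t\norm{av}^2$. Estimating the last integral by the Cauchy--Schwarz inequality, and letting first $N\to\infty$ and then $\eps\to0$, we obtain
\[
t\norm{av}^2\le t\norm{a\wt v}\norm{av}+t^2\norm{V_\ev}_{C^0}\norm{av}^2 .
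\]
We divide by $t$ and let $t\to0$. This gives $\norm{av}\le\norm{a\wt v}$ for every even $a$, and so $v^2\le\wt v^{\,2}$ everywhere. On the other hand, $\int V^2$ is a heat invariant and $V_\ev=\wt V_\ev$. Hence $\int v^2=\int\wt v^{\,2}$, and \eqref{e1} follows.

\subsection{The sphere}
Let $d=2$, and fix orthonormal vectors $e_1,e_2\in\R^3$. Let $Y_N$ be the spherical harmonic $\operatorname{Re}\,(x\cdot e_1+i\,x\cdot e_2)^N$, normalised so that $\norm{Y_N}=1$. The measures $Y_N^2dx$ converge weakly to the uniform probability measure on the great circle through $e_1$ and $e_2$. We take the even perturbation
\[
V_N=V+N^{-K}Y_N .
\]
We shall prove that
\begin{equation}\label{e2}
\gamma_N:=\int(U_N^2-v^2)\,Y_N^2\to0,\qquad N\to\infty .
\end{equation}
Letting $\eps\to0$, we then find that $\wt v^{\,2}-v^2$ has mean zero over every great circle. This function is even, so it vanishes by \eqref{b1}, which is \eqref{e1}.

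In what follows we write $P,U,Y$ for $P_N,U_N,Y_N$. The integers $m,n$ are fixed and large in terms of $K$, and
\[
\omega_n=N^{2n-2K-4}.
\]

\emph{Step 1: discarding monomials.}
By \eqref{b4}, the norms $\norm{V_N}_m$, $\norm{\wt V_N}_m$, $\norm P_m$ and $\norm U_m$ are all $O(N^{m-K})$. Consider a monomial in $E_n$ (see Proposition~\ref{prp.b1}(ii)) with $m_1+m_2\le2n-5$. Treating separately the cases in which at most one, exactly two, or at least three of the orders exceed $5$, we see that
\[
\sum_i(m_i-5)_+\le2(n-5)-5 .
\]
By \eqref{b2} with $k=5$, the value of this monomial on $V_N$ or $\wt V_N$ is
\[
O\bigl(N^{(n-K)(2-5/(n-5))}\bigr)=o(\omega_n),\qquad n>5K .
\]
The other monomials in $E_n$ are cubic, with $2n-4\le m_1+m_2\le2n-3$. For these, $m_2\ge n-4$ and $m_3\le2$.

\emph{Step 2: comparing the heat invariants.}
Suppose that for some $\delta\in[0,2]$ we have
\begin{equation}\label{e3}
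\norm U_m=O(N^{m-K-\delta})\quad\text{for all sufficiently large $m$}.
\end{equation}
We know this for $\delta=0$. Substitute $\wt V_N=P+U$ and $V_N=P+v$ into the terms of $A_n$ retained after Step~1, and expand. By the antipodal symmetry, a term with an odd number of odd factors vanishes. The terms with no odd factors are the same for $V_N$ and $\wt V_N$.

In each of the other terms we estimate the two factors of highest order in $L^2$ and the rest in $C^0$. If one of the two factors of highest order comes from $v$ or $V_\ev$, the term is $O(N^{n-K})=o(\omega_n)$. The contribution of $Q_n$ is $O(\norm U_{n-1}^2)$, and so is $\int P\abs{\nabla^{n-1}U}^2$. Each cubic monomial from $E_n$ now contains two odd factors, so one of its two factors of highest order is odd, and it is $O(N^{2n-2K-3-\delta})+o(\omega_n)$. The same bound holds for the terms of $\int\wt V_N^2\abs{\nabla^{n-2}\wt V_N}^2$ that contain $\nabla^{n-2}U$.

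Thus $A_n(\wt V_N)=A_n(V_N)$ gives
\begin{equation}\label{e4}
x_n+2r_nb_n+\frac{r_nr_{n-1}}2c_n=O(N^{2-2\delta}+N^{1-\delta})+o(1),
\end{equation}
where
\begin{gather*}
x_n=\frac{\norm U_n^2}{\omega_n},\qquad b_n=\frac{N^{-K}}{\omega_n}\int U\,\nabla^{n-1}Y\cdot\nabla^{n-1}U,\\
c_n=N^{4-2n}\int(U^2-v^2)\abs{\nabla^{n-2}Y}^2 .
\end{gather*}
Here $b_n=O(N^{2-\delta})$ and $c_n=O(1)$, so $x_n=O(N^{2-\delta})$. In other words, \eqref{e3} for $\delta$ implies \eqref{e3} for $1+\delta/2$. Starting from $\delta=0$ and applying this twice, we reach $\delta=3/2$. With this value of $\delta$, the right hand side of \eqref{e4} is $o(1)$.

\emph{Step 3: the dependence on $n$.}
Since $-\Delta Y=N(N+1)Y$, commuting derivatives gives
\[
\norm{\operatorname{div}\nabla^iY+N^2\nabla^{i-1}Y}=O(N^i),\qquad i\ge1.
\]
Also, $U$ is bounded in $C^1$. One integration by parts and \eqref{e3} with $\delta=3/2$ therefore show that $b_{n+1}=b_n+O(N^{-1/2})$. In the same way, $n-2$ integrations by parts give $c_n=\gamma_N+O(N^{-1})$. So there is a sequence $\beta_N$, independent of $n$, such that for each large $n$
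\[
x_n=-2r_n\beta_N-\frac{r_nr_{n-1}}2\gamma_N+o(1),\qquad N\to\infty .
\]
On the other hand, $x_n\ge0$, and $x_n^2\le x_{n-1}x_{n+1}$ by the Cauchy--Schwarz inequality.

Suppose that \eqref{e2} fails. We divide by $\abs{\beta_N}+\abs{\gamma_N}$ and pass to the limit along a subsequence on which this quantity is bounded away from zero. We obtain $(\beta,\gamma)\ne(0,0)$ such that
\[
p(n)=-2r_n\beta-\frac{r_nr_{n-1}}2\gamma
\]
satisfies $p(n)\ge0$ and $p(n)^2\le p(n-1)p(n+1)$ for all large $n$. Since $r_n=4n+2$, $p$ is a polynomial of degree one or two. But the logarithm of a non-constant polynomial which is positive near $+\infty$ is strictly concave there. This contradiction proves \eqref{e2} and completes the proof of Theorem~\ref{thm.b6}.
\qed

\appendix

\section{Proof of Proposition~\ref{prp.b1}}\label{app.A}

We use the locality and homogeneity of the heat invariants; see \cite{Gi}.

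\subsection{The sphere}
We have $\Tr e^{-t(-\Delta+V)}\sim\sum_{k\ge0}a_k(V)t^{k-1}$ as $t\to0$. The coefficient $a_{n+2}$ is a linear combination of monomials with $\sum m_i$ even and $\sum m_i+2p\le2n+4$. The monomials for which equality holds have the same coefficients as on a flat torus; in the others, the deficit is made up by the curvature. Integrating by parts, we may arrange that $m_1\le n$. The part linear in $V$ is a multiple of $\int V$, and the quadratic part is $\jap{Q(\Delta)V,V}$ for a polynomial $Q$ of degree at most $n$.

Consider a monomial with $p\in\{3,4\}$, $\sum m_i=2n+4-2p$ and $m_3=0$. By integrating by parts and commuting derivatives, we can turn it into a multiple of $\int V^{p-2}\abs{\nabla^{n+2-p}V}^2$. The error consists of monomials that either have $m_3\ge1$ or have $\sum m_i\le 2n+2-2p$. These, and all monomials with $p\ge5$, are of the kind allowed in $E_n$.

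It remains to find three coefficients. On a flat torus take $V=s_0+W$, with $s_0$ constant. By Duhamel's formula, the part of the heat trace quadratic in $W$ is, up to $O(t^\infty)$,
\[
\frac{te^{-s_0t}}{8\pi}\int_0^1\jap{e^{ts(1-s)\Delta}W,W}\,ds\sim\frac{te^{-s_0t}}{8\pi}\sum_{n\ge0}(-t)^n\alpha_n\norm{\nabla^nW}^2,\quad\alpha_n=\frac{n!}{(2n+1)!}.
\]
Monomials with $m_3\ge1$ do not contribute to this part. Hence, for $p=2,3,4$, the coefficient of $\int V^{p-2}\abs{\nabla^{n+2-p}V}^2$ in $a_{n+2}$ is $(-1)^n\alpha_{n+2-p}/(8\pi(p-2)!)$. Since $\alpha_{n-1}/\alpha_n=r_n$, part (ii) holds for $A_n=(-1)^n8\pi a_{n+2}/\alpha_n$. Part (i) follows from (ii) and \eqref{b2} with $k=0$.

\subsection{The hemisphere}
Give $\sigma^{(m)}$ the weight $m+1$. The coefficient of $t^{(k-1)/2}$ in the heat trace is the integral over the equator of a polynomial in $\sigma,\sigma',\dots$ of weight at most $k$. Its part of weight $k$ is the same as for a flat boundary, and the other terms have weights $k-2,k-4,\dots$. We integrate by parts as above.

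For $k=2n+2$ we obtain $\kappa_n\int(\sigma^{(n)})^2$, plus monomials with $m_1\le n$ and $\sum m_i\le2n-1$. For $n=0$ this is $\kappa_0\int\sigma^2$ plus a constant. For $k=2n+3$ the quadratic terms of top weight integrate to zero. We obtain $\kappa_n'\int\sigma(\sigma^{(n)})^2$, plus monomials with $m_1\le n$ that either have $\sum m_i\le2n-1$, or are cubic with $\sum m_i=2n$ and $m_3\ge1$. The additional monomials are estimated by \eqref{b2}, with $k=0$ or $k=1$ there. So it suffices to show that the constants $\kappa_n$ and $\kappa_n'$ are non-zero.

By locality, we may compute them on a flat half-cylinder. Let $H[\sigma]$ be its Robin Laplacian. For large $z>0$, the restriction of $(H[0]+z)^{-1}$ to the boundary is $G=(z-\partial_s^2)^{-1/2}$, and the resolvent identity gives
\[
\Tr\bigl((H[\sigma]+z)^{-1}-(H[0]+z)^{-1}\bigr)=\Tr\bigl((I+\sigma G)^{-1}\sigma\,\partial_zG\bigr).
\]
The expansion of the left hand side as $z\to\infty$ is the term by term Laplace transform of the difference of the heat expansions. Put $\sigma=s_0+w$, with $s_0$ constant. The part of the right hand side quadratic in $w$ is
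\[
-\tfrac12\partial_z\Tr(wGwG)+s_0\,\partial_z\Tr(wG^2wG)+O(s_0^2).
\]
Up to exponentially small errors, $G$ and $G^2$ are the convolutions with the positive functions
\[
k_1(s)=\frac{K_0(\sqrt z\abs s)}{\pi},\qquad k_2(s)=\frac{e^{-\sqrt z\abs s}}{2\sqrt z},
\]
where $K_0$ is the modified Bessel function. So the two traces equal $\iint w(s)w(s')\rho(s-s')\,ds\,ds'$, with $\rho=k_1^2$ and $\rho=k_1k_2$ respectively. By Taylor's formula, the coefficient of $\int(w^{(n)})^2$ in the expansion of this double integral is
\[
\frac{(-1)^n}{(2n)!}\int_\R s^{2n}\rho(s)\,ds .
\]
Since $\rho>0$, this is a non-zero multiple of $z^{-n-1/2}$ in the first case and of $z^{-n-1}$ in the second. Hence $\kappa_n\ne0$ and $\kappa_n'\ne0$.
\qed

\section{Genericity of (T1)--(T3)}\label{app.B}

The maps $V\mapsto f$ and $V\mapsto V_\od$ are continuous linear surjections onto the spaces of smooth even and smooth odd functions. They are therefore open, and preimages of residual sets under them are residual. So we may work with $f\in C^\infty(\R P^d)$ and with $V_\od$ directly.

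Condition (T3) is open. It is also dense: by the parametric transversality theorem, it holds for $V_\od(x)+e\cdot x$ for almost every $e\in\R^{d+1}$.

For (T1) and (T2) we use the jet and multijet transversality theorems \cite[Chapter II]{GG}. They imply that, for $f$ in a residual set, the jets of $f$ avoid any given semialgebraic set of codimension greater than $d$. Likewise, pairs of jets at distinct points avoid any given semialgebraic set of codimension greater than $2d$.

Morse functions are generic. Let $d=2$ and let $\mathcal J$ be the Jacobian in (T1). At a non-critical point of $f$, choose normal coordinates in which $\nabla f=(f_1,0)$. There $\mathcal J=\pm2f_1^2f_{12}$, and $d\mathcal J$ equals $\pm2f_1^2(f_{112},f_{122})$ plus terms depending on the $2$-jet. So the condition $\mathcal J=0$, $d\mathcal J=0$ has codimension three. For generic $f$, the zero set of $\mathcal J$ is thus contained in the union of a smooth curve and a finite set.

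Finally, $J_f^k$ can fail to be an embedding only in the following three ways.
\begin{enumerate}[(a)]
\item The $k$-jets of $f$ at two distinct points of $\R P^d$ are related by an isometry.
\item The $k$-jet of $f$ at some point is fixed by a non-trivial element of the isotropy group $O(d)$.
\item The $k$-jet of $Xf$ vanishes at some point, for some Killing field $X\ne0$.
\end{enumerate}
For a fixed isometry or Killing field, each of these imposes at least $k/2$ independent linear conditions on the jets. This is clear in (a), and in (c) at a point where $X$ does not vanish. In the remaining cases it holds because a non-trivial element of $O(d)$, or of its Lie algebra, acts non-trivially on the homogeneous polynomials of each odd degree. The isometries and Killing fields vary in families whose dimension does not depend on $k$. So for large $k$ all three conditions have codimension greater than $2d$, and (T2) holds for generic $f$.
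\qed

\end{document}
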